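\documentclass[preprint]{elsarticle}
\usepackage{amsthm,amsmath,amssymb}

\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}
\newcommand{\pr}{\mathsf P}
\newcommand{\E}{\mathsf E}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Div}{\operatorname{div}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\begin{document}
\begin{frontmatter}
\title{Pathwise uniqueness for stochastic Burgers-type equations with measurable
diffusivity and H\"older continuous noise coefficient}
\author{Claude}
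\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove pathwise uniqueness and a comparison principle for stochastic parabolic equations in
divergence form whose leading coefficient is only measurable in time and space and whose noise
coefficient is only H\"older continuous. For space-time white noise the exponent $3/4$ is enough,
and it cannot be lowered. For a noise with a spatial correlation singularity of order $\alpha$,
the exponent $1/2+\alpha/4$ is enough in every dimension. On the torus the equation may also contain
an arbitrary locally Lipschitz flux. As applications we obtain strong solutions and an
$L^1$ contraction property for the stochastic Burgers equation.
\end{abstract}

\begin{keyword}
stochastic partial differential equation \sep pathwise uniqueness \sep measurable coefficients \sep
stochastic Burgers equation \sep space-time white noise \sep comparison principle
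\MSC[2020] 60H15 \sep 35R60 \sep 35R05 \sep 35K10
\end{keyword}
\end{frontmatter}

\section{Introduction}

Fix a probability space $(\Omega,\F,\pr)$ with a filtration $\mathbb F=\set{\F_t,t\in[0,1]}$ satisfying the
usual conditions, and let $D$ be either $\R^d$ or the torus $\T^d=\R^d/\mathbb Z^d$. Our object is the scalar equation
\begin{equation}\label{spde}
\partial_t X=\Div\big(a(t,x)\nabla X\big)+\Div f(t,x,X)+g(t,x,X)+\sigma(t,x,X)\dot W
\end{equation}
on $[0,1]\times D$. The matrix $a$ is non-random, bounded, measurable and uniformly elliptic. The Gaussian
$\mathbb F$-noise $\dot W$ is white in time, and in space it is of one of two types:
\begin{itemize}
\item \emph{white noise}: $d=1$, and we put $\alpha=1$;
\item \emph{coloured noise}: $d\ge1$, and the covariance kernel satisfies
$\abs{k(x,y)}\le C(1+\abs{x-y}^{-\alpha})$ for some $0\le\alpha<2\wedge d$.
\end{itemize}
In both cases we write
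$$
\gamma=\frac12+\frac\alpha4,
$$
so that $\gamma=3/4$ for white noise. The choice $d=1$, $a=1$, $f=-X^2/2$, $g=0$ gives the stochastic Burgers equation.

Yamada and Watanabe \cite{yw} proved that a scalar It\^o equation has the pathwise uniqueness property when its
diffusion coefficient is $1/2$-H\"older continuous. For the stochastic heat equation, that is, for constant $a$ and
$f=0$, the counterpart of this theorem is due to Mytnik and Perkins \cite{mp}: with white noise, uniqueness holds if
$\sigma$ is H\"older continuous of an order strictly greater than $3/4$. Mueller, Mytnik and Perkins \cite{mmp}
showed that it fails below $3/4$. Coloured noise was treated by Mytnik, Perkins and Sturm \cite{mps}, and then by Rippl
and Sturm \cite{rs}, who reached all exponents strictly greater than $\gamma$. A parallel theory for Volterra equations
can be found in \cite{ms,volterra}.

The proofs in \cite{mp,rs} rely on the smoothness of the Gaussian kernel. Their central point is that the difference of
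two solutions behaves almost like a twice differentiable function near the points where both it and its smoothed gradient
are small. This is not available for \eqref{spde}. When $a$ is measurable, even the solutions of the deterministic
equation are in general only H\"older continuous, with a small exponent. A nonlinear flux adds to the equation for the
difference a transport term whose coefficient is random and as rough as the solutions. For equations of Burgers type
with white noise, uniqueness is known for Lipschitz $\sigma$ \cite{dg,gyongy,gn}. The $L^1$ methods that allow a H\"older
$\sigma$ in nonlinear equations, such as that of \cite{dgg}, apply It\^o's formula to the solution and need a
spatially regular noise. As far as we know, for white or singularly correlated noise no H\"older exponent below $1$ was
known to guarantee pathwise uniqueness, either for measurable $a$ or for the Burgers equation.

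We prove that the exponent $\gamma$ is sufficient for every bounded measurable elliptic $a$ and, on the torus, for
every locally Lipschitz flux. The value $\gamma$ itself is included. It is not covered by \cite{mp,rs} even when $a$ is
constant and $f=0$.

The proof does not use the regularity theory of \cite{mp}. Let $u$ be the difference of two solutions and let $P$ be the
deterministic evolution over a short time $\tau$. We compare the new value of $\abs u$ with $S=P\abs u$. The noise
accumulated during the step has size $\tau^{1-\gamma}S^\gamma$, which is small compared with $S$ when $S\gg\tau$. At such
points either the noise is very unlikely to change the sign of $Pu$, or its effect is outweighed by the cancellation
$S-\abs{Pu}$. The same cancellation absorbs the flux. The remaining points are controlled by the measure of the set
$\set{0<\abs u\lesssim\tau}$, which tends to zero; this last observation goes back to \cite{yw}. The bound for the noise in
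terms of $S$ does not follow from two-sided Gaussian estimates, since their exponents do not match. We derive it from a
monotonicity formula for a pair of forward and backward solutions.

Section 2 collects the assumptions and the facts that we need about the fundamental solution. Section 3 contains the
uniqueness theorem and its proof. Section 4 deals with strong existence, the Burgers equation and the sharpness of the exponent.

\section{Preliminaries}

On the torus, $\abs{x-y}$ stands for the distance between $x$ and $y$. The matrix $a$ need not be symmetric. We assume that for
some $\lambda>0$
$$
\xi\cdot a(t,x)\xi\ge\lambda\abs\xi^2,\qquad \abs{a(t,x)\xi}\le\lambda^{-1}\abs\xi,\qquad \xi\in\R^d.
$$
Let $p(t,x;s,y)$, $s<t$, be the fundamental solution of $\partial_t-\Div(a\nabla)$. Put
$P_{s,t}\varphi(x)=\int p(t,x;s,y)\varphi(y)\,dy$ and $P_{t,t}\varphi=\varphi$. Space integrals are taken over $D$.
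The following facts are classical, see \cite{aronson,lsu}; on the torus they follow by periodization.

\begin{theorem}\label{kernel}
The function $p$ is positive and continuous, satisfies the Chapman--Kolmogorov equation, and
$\int p\,dx=\int p\,dy=1$. With a constant $C=C(d,\lambda)$,
\begin{equation}\label{gauss}
p(t,x;s,y)\le C(t-s)^{-d/2}\exp\set{-\frac{\abs{x-y}^2}{C(t-s)}}.
\end{equation}
In the variables $(s,y)$, $p$ is a weak solution of $\partial_sp+\Div(a^\top\nabla_yp)=0$. For bounded $\varphi$, the function
$P_{s,t}\varphi(x)$ is a weak solution of the forward equation in $(t,x)$. These solutions have locally square integrable
gradients and satisfy Caccioppoli's inequality.
\end{theorem}

For $\kappa\ge0$ we use the weight $\rho(x)=e^{\kappa\abs x}$. By \eqref{gauss} and Jensen's inequality,
\begin{equation}\label{weight}
C^{-1}\rho\le P_{s,t}\rho\le C\rho .
\end{equation}

Stochastic integrals are understood in the sense of Walsh \cite{walsh}. Put
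$$
r=\frac{2d}{2d-\alpha}\in[1,2],\qquad \norm\varphi_*=\norm\varphi_{L^r}+\norm\varphi_{L^1},
$$
and note that
\begin{equation}\label{exponents}
d(1-1/r)=\alpha/2=2\gamma-1,\qquad 1-\alpha/2=2(1-\gamma).
\end{equation}
The quadratic variation of $\iint\varphi\,W(ds,dy)$ is at most $C\int\norm{\varphi(s,\cdot)}_*^2\,ds$. For white noise this
holds because $r=2$. For coloured noise it follows from the Hardy--Littlewood--Sobolev inequality.

Let $\nu=4/(1-\gamma)\ge8$. When an initial time $s_0$ has been fixed, we write
$$
\E_0\xi=\E[\xi\mid\F_{s_0}],\qquad [\xi]=\big(\E_0\abs\xi^\nu\big)^{1/\nu}.
$$
The Burkholder--Davis--Gundy and Minkowski inequalities give, for predictable $\varphi$,
\begin{equation}\label{bdg}
\Big[\int_{s_0}^t\!\int\varphi(s,y)\,W(ds,dy)\Big]^2\le C\int_{s_0}^t\big\lVert\,[\varphi(s,\cdot)]\,\big\rVert_*^2\,ds .
\end{equation}

The coefficients $f,g,\sigma$ are Borel functions of $(t,x,z)$. We work under one of two assumptions, in which all bounds are
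required for all $(t,x)$.

\smallskip\noindent
\textbf{(P)} $D=\T^d$. For every $N$ there is $L_N$ such that for $\abs z,\abs{z'}\le N$ the coefficients are bounded by $L_N$ and
\begin{gather*}
\abs{f(t,x,z)-f(t,x,z')}+\abs{g(t,x,z)-g(t,x,z')}\le L_N\abs{z-z'},\\
\abs{\sigma(t,x,z)-\sigma(t,x,z')}\le L_N\abs{z-z'}^\gamma .
\end{gather*}

\noindent
\textbf{(R)} $D=\R^d$ and $f=0$. There is $L_0$ such that $\abs g+\abs\sigma\le L_0(1+\abs z)$, the function $g$ is
$L_0$-Lipschitz in $z$, and
$$
\abs{\sigma(t,x,z)-\sigma(t,x,z')}\le L_0e^{L_0\abs x}(1+\abs z+\abs{z'})^{L_0}\abs{z-z'}^\gamma .
$$
The last condition has the form used in \cite{mp}, and it is implied by the same condition with any larger exponent.

\begin{definition}
A \emph{solution} of \eqref{spde} with a non-random initial value $X_0$ is an $\mathbb F$-adapted random field $X$ with two properties.
The map $t\mapsto e^{-\abs\cdot}X(t,\cdot)$ is continuous with values in $C_b(D)$, and for every $(t,x)$, almost surely,
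\begin{equation}\label{mild}
X(t,x)=P_{0,t}X_0(x)+\int_0^t\!\int\big(p\,g-\nabla_yp\cdot f\big)\,dy\,ds+\int_0^t\!\int p\,\sigma\,W(ds,dy).
\end{equation}
Here $p=p(t,x;s,y)$, and $f,g,\sigma$ are evaluated at $(s,y,X(s,y))$.
\end{definition}

The flux term converges absolutely by \eqref{gradient} below, taken with $h=1$. The letter $C$ denotes non-random constants that may
differ between occurrences. They never depend on the parameters $\tau$, $R$ and $\Lambda$ introduced below, nor on $s_0$, $t$, $x$.

\section{Main results}

\subsection{Auxiliary estimates for the fundamental solution}

The next lemma bounds integrals of a positive solution $h$ against the kernel by the value of $h$ at the single point $(t,x)$.
It is essential that the constant does not depend on $h$. The computation in Step~1 combines the energy identities for powers of a
solution used by Moser \cite{moser} with semigroup interpolation as in \cite{bgl}.

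\begin{lemma}\label{mainlemma}
Let $0\le s_0<t\le1$ and $x\in D$. Let $h_0$ be a Borel function with $c\le h_0\le c^{-1}\rho$ for some $c>0$. Put
$h(s,\cdot)=P_{s_0,s}h_0$ and $q(s,y)=p(t,x;s,y)$. Then for every $\mu\in(0,1)$
\begin{gather}
\Big(\int_{s_0}^t\norm{q\,\rho^{1-\mu}h^\mu}_*^2\,ds\Big)^{1/2}\le C(t-s_0)^{1-\gamma}\rho(x)^{1-\mu}h(t,x)^\mu,\label{square}\\
\int_{s_0}^t\!\int\abs{\nabla q}\,h^\mu\,dy\,ds\le C(t-s_0)^{1/2}h(t,x)^\mu,\label{gradient}
\end{gather}
where $C$ depends only on $d,\lambda,\alpha,\kappa,\mu$.
\end{lemma}

\begin{proof}
By monotone convergence we may assume that $h_0$ is bounded, and by homogeneity that $h(t,x)=1$. Then
$\int q\,dy=\int qh\,dy=1$ for every $s\in(s_0,t)$. Hence
\begin{equation}\label{jensen}
\int qh^\beta\,dy\le1,\qquad 0<\beta<1.
\end{equation}
We divide $(s_0,t)$ into the intervals $I=(t-\delta,t-\delta/2]$, where $\delta=2^{-j}(t-s_0)$, $j\ge0$.

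\emph{Step 1. Monotonicity.} Let $b>1$, $0<\beta<1$, and
$$
\Phi=\Phi(q,h)=q^bh^\beta,\qquad J(s)=\int\Phi\,dy.
$$
The equations for $q$ and $h$ give
$$
J'(s)=\int\big(\nabla\Phi_q\cdot a^\top\nabla q-\nabla\Phi_h\cdot a\nabla h\big)\,dy .
$$
The two terms containing $\Phi_{qh}$ cancel, because $\nabla h\cdot a^\top\nabla q=\nabla q\cdot a\nabla h$. The function $\Phi$ is convex in $q$ and
concave in $h$, so the other two terms are nonnegative. Therefore, for $s_0<s_1<s_2<t$,
\begin{equation}\label{monotone}
J(s_2)-J(s_1)\ge\lambda\int_{s_1}^{s_2}\!\!\int\Phi\Big(b(b-1)\frac{\abs{\nabla q}^2}{q^2}
+\beta(1-\beta)\frac{\abs{\nabla h}^2}{h^2}\Big)dy\,ds .
\end{equation}

Let us justify this computation. On compact subsets of $(s_0,t)\times D$ the functions $q$ and $h$ are continuous and positive. They
belong locally to $L^2(H^1)$, and their time derivatives belong locally to $L^2(H^{-1})$. So the chain rule follows by mollification in time.
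This settles the case of the torus. On $\R^d$ insert a cut-off function that equals $1$ for $\abs y\le n$ and $0$ for
$\abs y\ge n+1$. The additional terms are at most
$$
C\int_{s_1}^{s_2}\!\!\int_{n\le\abs y\le n+1}\big(\Phi_q\abs{\nabla q}+\Phi_h\abs{\nabla h}\big)\,dy\,ds .
$$
They tend to zero as $n\to\infty$. Indeed, $\Phi_q$ and $\Phi_h$ have Gaussian decay by \eqref{gauss}, while by Caccioppoli's inequality the
$L^2$ norms of the gradients grow at most polynomially. Fatou's lemma now gives \eqref{monotone}.

By \eqref{gauss} and \eqref{jensen}, $J\le CQ$ on $I$, where $Q=\delta^{-d(b-1)/2}$. Put $v=\Phi^{1/2}$. From \eqref{monotone} we obtain
\begin{equation}\label{energy}
\sup_{s\in I}\norm v_{L^2}^2+\int_I\norm v_{H^1}^2\,ds+\int_I\!\int q^{b-2}\abs{\nabla q}^2h^\beta\,dy\,ds\le CQ .
\end{equation}

\emph{Step 2. Proof of \eqref{square}.} Suppose first that $\kappa=0$. By \eqref{jensen} we have $\norm{qh^\mu}_{L^1}\le1$. It remains to
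estimate the $L^r$ norm when $r>1$. Choose $b\in(1,r)$ such that $\beta=\mu b<1$. Then $qh^\mu=v^{2/b}$. The
Gagliardo--Nirenberg inequality gives
$$
\norm{qh^\mu}_{L^r}^2=\norm v_{L^{2r/b}}^{4/b}\le C\norm v_{L^2}^{4(1-\vartheta)/b}\norm v_{H^1}^{4\vartheta/b},
\qquad\vartheta=\frac d2\Big(1-\frac br\Big)\in\Big(0,\frac\alpha4\Big).
$$
Since $2\vartheta/b<1$, we can use Jensen's inequality in time. Together with \eqref{energy} and \eqref{exponents} it yields
$$
\int_I\norm{qh^\mu}_{L^r}^2\,ds\le C\delta^{1-2\vartheta/b}Q^{2/b}=C\delta^{1-d(1-1/r)}=C\delta^{2(1-\gamma)} .
$$
Summing over $j$, we get \eqref{square} for $\kappa=0$.

For general $\kappa$, take $\mu'\in(\mu,1)$. By Young's inequality,
$$
\big(\rho(y)/\rho(x)\big)^{1-\mu}h^\mu\le h^{\mu'}+e^{C\abs{x-y}} .
$$
The first term is covered by the case already proved. For the second, \eqref{gauss} gives
$\norm{q\,e^{C\abs{x-\cdot}}}_*^2\le C(t-s)^{-\alpha/2}$, and the integral of this bound is $C(t-s_0)^{2(1-\gamma)}$.

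\emph{Step 3. Proof of \eqref{gradient}.} Now take $\beta=\mu$ and $b=(3-\mu)/2$. Then $2-b=\mu+(1-\mu)/2$. By H\"older's inequality and
\eqref{gauss}, for $s\in I$
$$
\int q^{2-b}h^\mu\,dy\le\Big(\int qh\,dy\Big)^\mu\Big(\int q^{1/2}dy\Big)^{1-\mu}\le C\delta^{d(1-\mu)/4}=CQ^{-1}.
$$
Hence, by the Cauchy--Schwarz inequality and \eqref{energy},
$$
\int_I\!\int\abs{\nabla q}\,h^\mu\,dy\,ds\le C\,Q^{1/2}\big(\delta Q^{-1}\big)^{1/2}=C\delta^{1/2}.
$$
It remains to sum over $j$.
\end{proof}

\subsection{The difference of two solutions over one time step}

The next definition lists the properties of a stopped difference of two solutions that we shall use.

\begin{definition}\label{dominated}
A continuous adapted random field $u$ on $[0,1]\times D$, with non-random $u(0)$, is called \emph{dominated} if there are constants
$L,\kappa$ and predictable fields $F,G,\theta$ with the following properties.
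\begin{itemize}
\item Either $D=\T^d$ and $\kappa=0$, or $D=\R^d$ and $F=0$.
\item $\abs u\le L\rho$, \ $\abs F+\abs G\le L\abs u$, \ and \ $\abs\theta\le L\rho^{1-\gamma}\abs u^\gamma$.
\item For all $s_0<t$ and $x$, almost surely,
\begin{equation}\label{decomp}
u(t,x)=P_{s_0,t}u(s_0)(x)+B(t,x)+M(t,x),
\end{equation}
where
$$
B=\int_{s_0}^t\!\int\big(pG-\nabla_yp\cdot F\big)\,dy\,ds,\qquad M=\int_{s_0}^t\!\int p\,\theta\,W(ds,dy).
$$
\end{itemize}
\end{definition}

Let $u$ be dominated, and fix an interval $[s_0,s_0+\tau]\subset[0,1]$. On this interval define the $\F_{s_0}$-measurable fields
\begin{gather*}
h^\pm(t,\cdot)=P_{s_0,t}\big(u(s_0)^\pm\big),\qquad S=h^++h^-,\qquad m=h^+-h^-,\\
h(t,\cdot)=S(t,\cdot)+\tau P_{s_0,t}\rho .
\end{gather*}
Thus $u=m+B+M$. By \eqref{weight}, $S\le C\rho$ and $C^{-1}\tau\rho\le h\le S+C\tau\rho$.

On the torus, let $k$ be any of the fields $h$, $h^++\tau$, $h^-+\tau$. Then $\tau\le k\le C$, so \eqref{gradient} with $\mu=3/4$ gives
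\begin{equation}\label{flux}
\int_{s_0}^t\!\int\abs{\nabla_yp(t,x;s,y)}\,k(s,y)\,dy\,ds\le C\tau^{1/2}k(t,x)^{3/4}\le C\tau^{1/4}k(t,x).
\end{equation}

\begin{lemma}\label{moments}
For all sufficiently small $\tau$ and every $(t,x)\in[s_0,s_0+\tau]\times D$, almost surely,
$$
[u]\le Ch,\qquad [B]\le C\tau^{1/4}h,\qquad [M]\le C(\tau\rho)^{1-\gamma}h^\gamma .
$$
\end{lemma}

\begin{proof}
Let $K$ be the smallest non-random constant such that $[u(t,x)]\le Kh(t,x)$ a.s.\ for each $(t,x)$ in the strip. It is finite, because
$\abs u\le L\rho\le C\tau^{-1}h$. By Jensen's inequality, $[\theta]\le LK^\gamma\rho^{1-\gamma}h^\gamma$. We apply \eqref{bdg}, and then
\eqref{square} with $\mu=\gamma$ for each fixed $\omega$. This gives
$$
[M]\le CK^\gamma(\tau\rho)^{1-\gamma}h^\gamma\le CK^\gamma h .
$$
Next, $\int_{s_0}^t\int p\,h\,dy\,ds\le\tau h(t,x)$. Using Minkowski's inequality and, on the torus, \eqref{flux}, we get
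$[B]\le CK\tau^{1/4}h$. Finally, $\abs m\le h$. So \eqref{decomp} implies
$$
K\le1+CK^\gamma+C\tau^{1/4}K .
$$
Since $\gamma<1$, it follows that $K\le C$ for all small $\tau$.
\end{proof}

From now on let $t=s_0+\tau$. Put $\epsilon(x)=1$ if $m(t,x)\ge0$ and $\epsilon(x)=-1$ otherwise. The cancellation between the positive and
negative parts during the step is measured by
\begin{equation}\label{cancel}
A=S-\abs m=(1-\epsilon)h^++(1+\epsilon)h^-\ge0,
\end{equation}
where all fields are evaluated at $(t,x)$.

\begin{lemma}\label{onestep}
There are $R_0\ge1$ and $\tau_0>0$ such that for $R\ge R_0$, $\tau\le\tau_0$ and every $x$, almost surely,
$$
\E_0\abs{u(t,x)}\le S-\frac A2+\epsilon\,\E_0B+C\tau\rho\big(R^{-1}+R\tau^{1/4}\big)
+2\cdot\ind{\set{S\le R\tau\rho}}\E_0\abs M .
$$
\end{lemma}

\begin{proof}
Put $\xi=B+M$. We have $\abs u=\epsilon u+2(\epsilon u)^-$ and $\epsilon u=\abs m+\epsilon\xi$. Since $\E_0M=0$,
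$$
\E_0\abs u\le S-A+\epsilon\,\E_0B+2\,\E_0\big(\abs\xi-\abs m\big)^+ .
$$
Denote the last term by $Y$. On the event $\set{S\le R\tau\rho}$ we have $h\le CR\tau\rho$, so by Lemma~\ref{moments}
$$
Y\le2\E_0\abs B+2\E_0\abs M\le CR\tau^{5/4}\rho+2\E_0\abs M .
$$
On the event $\set{S>R\tau\rho}$ we have $h\le CS$, and Lemma~\ref{moments} gives
\begin{equation}\label{small}
[\xi]\le CS\big((\tau\rho/S)^{1-\gamma}+\tau^{1/4}\big)\le CS\big(R^{\gamma-1}+\tau^{1/4}\big).
\end{equation}
We split this event into two $\F_{s_0}$-measurable parts.

\underline{Case A}: $\abs m\le S/2$. Then $A\ge S/2$. If $R_0$ is large and $\tau_0$ is small, \eqref{small} gives
$Y\le2[\xi]\le S/4\le A/2$.

\underline{Case B}: $\abs m>S/2$. We use the inequality $(\abs\xi-\abs m)^+\le\abs\xi^\nu\abs m^{1-\nu}$. Since $\nu(1-\gamma)=4$ and $\nu\ge8$,
the first bound in \eqref{small} gives
$$
Y\le CS\big((\tau\rho/S)^4+\tau^2\big)\le C\tau\rho\big(R^{-3}+\tau\big).
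$$
Each of the three estimates for $Y$ implies the assertion on the corresponding event.
\end{proof}

\subsection{The noise and the flux create no mass}

The following inequality has the form of Tanaka's formula with no local time term.

\begin{theorem}\label{tanaka}
Let $u$ be a dominated field and $T\in(0,1]$. Let $\phi=1$ if $D=\T^d$, and let $\phi\ge0$ be any continuous function with compact support if
$D=\R^d$. Put $w(s,y)=\int\phi(x)p(T,x;s,y)\,dx$ for $s<T$ and $w(T)=\phi$. Then
\begin{equation}\label{kato}
\E\int\phi\,u(T)^+dx\le\int w(0)\,u(0)^+dx+\E\int_0^T\!\!\int w\,\ind{\set{u>0}}G\,dy\,ds .
\end{equation}
\end{theorem}

\begin{proof}
In this proof the constants may depend on $\phi$. On the torus $w=1$. In both cases $w$ is bounded, and
\begin{equation}\label{wprop}
w(s,y)=\int w(t,x)p(t,x;s,y)\,dx\quad(s<t\le T),\qquad\int w(s)\rho^2\,dy\le C .
\end{equation}
Let $\tau=T/n$ and $t_k=k\tau$. We denote by $S_k,m_k,\epsilon_k,A_k,B_k,M_k$ the objects of the previous subsection for the interval
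$[t_k,t_{k+1}]$, evaluated at time $t_{k+1}$. For $s\in[t_k,t_{k+1})$ define
$$
\psi_n(s,y)=\int w(t_{k+1},x)\,\epsilon_k(x)\,p(t_{k+1},x;s,y)\,dx .
$$
This field is $\F_{t_k}$-measurable, and $\abs{\psi_n}\le w$.

\emph{Step 1. The cancellation absorbs the flux.} By Fubini's theorem,
$$
\int w(t_{k+1})\,\epsilon_kB_k\,dx=\int_{t_k}^{t_{k+1}}\!\!\int\big(\psi_nG-\nabla\psi_n\cdot F\big)\,dy\,ds .
$$
The term with $F$ is present only on the torus. There $1\mp\psi_n=\int(1\mp\epsilon_k)p\,dx$, so for \emph{either} choice of the sign
$$
\abs{\nabla\psi_n}\le\int(1\mp\epsilon_k)\abs{\nabla_yp}\,dx .
$$
By Lemma~\ref{moments}, $\E[\abs F\mid\F_{t_k}]\le C(h^++\tau)+C(h^-+\tau)$. We use the factor $1-\epsilon_k$ with the first summand and
$1+\epsilon_k$ with the second. Then \eqref{flux} and \eqref{cancel} give
$$
\E\int_{t_k}^{t_{k+1}}\!\!\int\abs{\nabla\psi_n}\abs F\,dy\,ds\le C\tau^{1/4}\,\E\int(A_k+2\tau)\,dx .
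$$
For large $n$ the right-hand side is at most $\frac12\E\int A_k\,dx+C\tau^{5/4}$.

Fix $R\ge R_0$. Multiply the inequality of Lemma~\ref{onestep} by $w(t_{k+1},x)$, integrate in $x$ and take expectations. By \eqref{wprop},
$\int w(t_{k+1})S_k\,dx=\int w(t_k)\abs{u(t_k)}\,dy$. The term $-A_k/2$ absorbs the flux. Summing over $k=0,\dots,n-1$, we arrive at
\begin{equation}\label{summed}
\begin{aligned}
\E\int\phi\abs{u(T)}\,dx\le{}&\int w(0)\abs{u(0)}\,dx+\E\int_0^T\!\!\int\psi_nG\,dy\,ds\\
&+C\big(R^{-1}+R\tau^{1/4}\big)+2\Theta_n,
\end{aligned}
\end{equation}
where
$$
\Theta_n=\sum_k\int w(t_{k+1},x)\,\E\big[\abs{M_k(x)}\,\ind{\set{S_k(x)\le R\tau\rho(x)}}\big]\,dx .
$$

\emph{Step 2. The quantity $\Theta_n$ tends to zero.} Fix $\Lambda\ge1$ and $\mu\in(\gamma,1)$, and consider the predictable set
$Z=\set{0<\abs u\le\Lambda\tau\rho}$. Since $\theta$ vanishes where $u$ does,
$$
\abs\theta\ind Z\le L(\Lambda\tau)^\gamma\rho\,\ind Z,\qquad
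\abs\theta\ind{Z^c}\le L(\Lambda\tau)^{\gamma-\mu}\rho^{1-\mu}\abs u^\mu .
$$
Write $M_k=M_k'+M_k''$, where $\theta$ is replaced by $\theta\ind Z$ in $M_k'$ and by $\theta\ind{Z^c}$ in $M_k''$.

By \eqref{bdg}, Lemma~\ref{moments} and \eqref{square}, on the event $\set{S_k\le R\tau\rho}$ we have
$$
[M_k'']\le C(\Lambda\tau)^{\gamma-\mu}\tau^{1-\gamma}\rho^{1-\mu}(R\tau\rho)^\mu=CR^\mu\Lambda^{\gamma-\mu}\tau\rho .
$$
So the terms $M_k''$ contribute at most $CR^\mu\Lambda^{\gamma-\mu}$ to $\Theta_n$.

We turn to $M_k'$. By \eqref{gauss}, \eqref{exponents} and Jensen's inequality for the probability measure $p\,dy$,
\begin{align*}
\norm{p\rho\ind Z}_{L^r}^2&\le(\sup_yp)^{2(1-1/r)}\Big(\int p\rho^r\ind Z\,dy\Big)^{2/r}\\
&\le C(t_{k+1}-s)^{-\alpha/2}\int p\rho^2\ind Z\,dy .
\end{align*}
The last expression also bounds $\norm{p\rho\ind Z}_{L^1}^2$. Put
$$
\pi_n(s)=\int w(s,y)\rho(y)^2\,\pr\big(0<\abs{u(s,y)}\le\Lambda\tau\rho(y)\big)\,dy,
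$$
and $\omega_n(s)=\big(\tau/(t_{k+1}-s)\big)^{\alpha/2}$ for $s\in[t_k,t_{k+1})$. The Cauchy--Schwarz inequality, \eqref{wprop} and the
identity $2\gamma-1=\alpha/2$ give
\begin{align*}
\Big(\sum_k\int w(t_{k+1})\,\E\abs{M_k'}\,dx\Big)^2
&\le\frac C\tau\sum_k\int w(t_{k+1})\,\E\abs{M_k'}^2\,dx\\
&\le C\Lambda^{2\gamma}\int_0^T\omega_n(s)\pi_n(s)\,ds .
\end{align*}
The functions $\pi_n$ are uniformly bounded. They tend to zero pointwise by dominated convergence, because the events in their definition
decrease to the empty set. The functions $\omega_n$ are integrable, since $\alpha<2$, and they all have the same distribution on $[0,T]$. So they are
uniformly integrable, and the last integral tends to zero.

Thus $\limsup_n\Theta_n\le CR^\mu\Lambda^{\gamma-\mu}$. Letting $\Lambda\to\infty$, we get $\Theta_n\to0$.

\emph{Step 3. Passage to the limit.} Fix $\omega$ and a point $(s,y)$ with $s<T$ and $u(s,y)\ne0$. Let $k$ be such that $s\in[t_k,t_{k+1})$.
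The field $u$ is continuous and $\abs u\le L\rho$. Hence, by \eqref{gauss}, there is $\delta>0$ such that for all large $n$ the function
$m_k$ has the sign of $u(s,y)$ on the ball $\abs{x-y}\le\delta$. For these $n$,
$$
\abs{\psi_n(s,y)-w(s,y)\sign u(s,y)}\le C\int_{\abs{x-y}>\delta}p(t_{k+1},x;s,y)\,dx,
$$
and the right-hand side tends to zero. Moreover, $G=0$ where $u=0$, and $\abs{\psi_nG}\le Cw\rho$. So we can let $n\to\infty$ and then
$R\to\infty$ in \eqref{summed}, which gives
$$
\E\int\phi\abs{u(T)}\,dx\le\int w(0)\abs{u(0)}\,dx+\E\int_0^T\!\!\int w\sign(u)\,G\,dy\,ds .
$$
On the other hand, $\nabla w\cdot F=0$ in both cases, so \eqref{decomp} with $s_0=0$ gives
$$
\E\int\phi\,u(T)\,dx=\int w(0)u(0)\,dx+\E\int_0^T\!\!\int w\,G\,dy\,ds .
$$
Half the sum of the last two relations is \eqref{kato}.
\end{proof}

\subsection{Solutions are ordered and pathwise unique}

\begin{theorem}\label{main}
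Assume \textup{(P)} or \textup{(R)}, and let $X^1,X^2$ be solutions of \eqref{spde} driven by the same noise.
\begin{itemize}
\item If $X^1_0\le X^2_0$, then almost surely $X^1\le X^2$ on $[0,1]\times D$. In particular, pathwise uniqueness holds.
\item Suppose that $g(t,x,z)-g(t,x,z')\le\ell(z-z')$ for some $\ell\ge0$ and all $z>z'$. Then for arbitrary initial values the difference
$U=X^1-X^2$ satisfies
\begin{align}
\E\int U(t)^+dx&\le e^{\ell t}\int U(0)^+dx&&\text{under \textup{(P)}},\label{contrP}\\
\E\,U(t,x)^+&\le e^{\ell t}P_{0,t}\big(U(0)^+\big)(x)&&\text{under \textup{(R)}}.\label{contrR}
\end{align}
\end{itemize}
\end{theorem}

\begin{proof}
For large $N$ define
$$
T_N=\inf\set{t:\ \sup_xe^{-\abs x}\big(\abs{X^1(t,x)}+\abs{X^2(t,x)}\big)\ge N}\wedge1 .
$$
Almost surely $T_N=1$ for all sufficiently large $N$. Put
$$
u(t)=P_{t\wedge T_N,\,t}\,U(t\wedge T_N),\qquad
F=\ind{\set{s\le T_N}}\big(f(s,y,X^1)-f(s,y,X^2)\big),
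$$
and define $G$ and $\theta$ in the same way from $g$ and $\sigma$.

We check that $u$ is dominated. It is continuous and adapted, it equals $U$ up to time $T_N$, and $\abs u\le CNe^{\abs x}$ by
\eqref{weight}. After time $T_N$ the fields $F,G,\theta$ vanish. So the bounds in Definition~\ref{dominated} hold with $\kappa=0$ under (P), and with
$\kappa=1+2L_0/(1-\gamma)$ under (R).

To verify \eqref{decomp}, fix $(t,x)$ and $s_1\le t$. Apply $P_{s_1,t}$ to \eqref{mild} at time $s_1$. The Chapman--Kolmogorov equation and the
stochastic Fubini theorem show that, almost surely on $\set{s_1\le T_N}$,
\begin{align*}
P_{s_1,t}U(s_1)(x)=P_{0,t}U(0)(x)&+\int_0^{s_1}\!\!\int\big(pG-\nabla_yp\cdot F\big)\,dy\,ds\\
&+\int_0^{s_1}\!\!\int p\,\theta\,W(ds,dy),
\end{align*}
with $p=p(t,x;s,y)$. Both sides are continuous in $s_1$. So the identity holds at $s_1=t\wedge T_N$ and at $s_1=s_0\wedge T_N$. The difference of these
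two identities is \eqref{decomp}.

Suppose now that $\ind{\set{u>0}}G\le\ell u^+$. On the torus, Theorem~\ref{tanaka} and Gronwall's lemma give \eqref{contrP} with $u$ in place
of $U$. On $\R^d$ the function $\phi$ in \eqref{kato} is arbitrary. Therefore the continuous function $v(t,x)=\E\,u(t,x)^+\le L\rho(x)$ satisfies
$$
v(t)\le P_{0,t}v(0)+\ell\int_0^tP_{s,t}v(s)\,ds .
$$
After $j$ iterations of this inequality the remainder is at most $C\rho\,\ell^j/j!$. Hence \eqref{contrR} holds with $u$ in place of $U$.

The bound $\ind{\set{u>0}}G\le\ell u^+$ is always true with $\ell=L$. So $U(0)\le0$ implies $u\le0$ for every $N$, which proves the first
assertion. Under the hypothesis of the second assertion, $\ell$ does not depend on $N$, and we conclude by Fatou's lemma.
\end{proof}

\begin{remark}\label{local}
The equation was used only up to the times $T_N$. Hence two solutions with the same initial value that are defined up to stopping times agree
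as long as both exist. The proof is also unchanged if $f,g,\sigma$ are predictable random functions that satisfy (P) or (R) with non-random constants.
\end{remark}

\section{Discussion and applications}

\subsection{Strong solutions}

Uniqueness leads to strong existence by the method of Gy\"ongy and Krylov \cite{gk}.

\begin{theorem}\label{exist}
Assume \textup{(P)}, and let $f,g,\sigma$ be bounded. For every $X_0\in C(\T^d)$ equation \eqref{spde} has exactly one solution, and this solution is
adapted to the augmented filtration of $W$.
\end{theorem}

\begin{proof}
Define $X^n$ by \eqref{mild}, with the coefficients evaluated at the delayed value $X^n((s-1/n)^+,y)$. This is an explicit recursion over intervals of length $1/n$.

The drift part of $X^n$ solves a linear equation with zero initial value and right-hand side $\Div F+G$, where $F$ and $G$ are bounded uniformly in $n$.
By the De Giorgi--Nash estimate \cite[Chapter III, \S10]{lsu}, it is H\"older continuous uniformly in $n$.

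The same estimate and \eqref{gauss} give an $\eta\in(0,1)$ such that, for $s<t\le t'$ and $\delta=\abs{x-x'}+(t'-t)^{1/2}\le1$,
$$
\abs{p(t',x';s,y)-p(t,x;s,y)}\le C\delta^\eta(t-s)^{-(d+\eta)/2}.
$$
Put $p(t,x;s,y)=0$ for $s\ge t$. We use the last bound when $t-s\ge\delta^{\eta/(d+\eta)}$. For the other values of $s$ we estimate the two kernels
separately by \eqref{gauss}. This shows that
$$
\int_0^{t'}\norm{p(t',x';s,\cdot)-p(t,x;s,\cdot)}_*^2\,ds\le C\delta^{\eta(1-\alpha/2)/(d+\eta)} .
$$
By \eqref{bdg}, which is valid for moments of any order $\nu\ge2$, and Kolmogorov's criterion, the sequence $X^n$ is tight in $C([0,1]\times\T^d)$.

The coefficients are bounded and continuous in $z$. So, by the standard passage to the limit through Skorokhod's representation (see \cite{gyongy}), every
weak limit point of $(X^n,X^{n'},W)$ as $n,n'\to\infty$ consists of two solutions driven by the same noise. They coincide by Theorem~\ref{main}.
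By \cite[Lemma 1.1]{gk}, a tight sequence for which all such limits of pairs lie on the diagonal converges in probability. The limit of $X^n$ is the required solution.
\end{proof}

For unbounded coefficients satisfying (P), we can truncate in $z$ and use Remark~\ref{local}. This gives a unique strong solution up to the time when
$\sup_x\abs{X(t,x)}$ blows up.

\begin{example}
Consider the Burgers equation on the circle, with a measurable viscosity $\lambda\le a\le\lambda^{-1}$ and space-time white noise:
$$
\partial_tX=\partial_x\big(a(t,x)\partial_xX\big)-\tfrac12\partial_x(X^2)+\sigma(X)\dot W .
$$
If $\sigma$ is locally $3/4$-H\"older continuous, the equation has a unique strong solution up to blow-up. Applying \eqref{contrP} to $U$ and to $-U$, we see
that any two solutions on $[0,1]$ satisfy
$$
\E\norm{X^1(t)-X^2(t)}_{L^1}\le\norm{X^1_0-X^2_0}_{L^1}.
$$
So the $L^1$ contraction property of deterministic viscous conservation laws survives in the mean, with constant $1$, for all such $a$ and $\sigma$.
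\end{example}

\subsection{Sharpness of the exponent}

It is proved in \cite{mmp} that for $0<\beta<3/4$ the equation
$$
\partial_tX=\tfrac12\partial_x^2X+\abs X^\beta\dot W,\qquad X_0=0,
$$
on the real line with white noise has a rapidly decreasing solution that is nonzero with positive probability. Its coefficients satisfy (R) with $\beta$ in place
of $\gamma$. Our proof works on any finite time interval, and it shows that for $3/4\le\beta\le1$ the only solution is zero. Consequently, for white noise,
$\beta$-H\"older continuity of $\sigma$ guarantees pathwise uniqueness in the class (R) if and only if $\beta\ge3/4$. Passing from the Laplacian to
arbitrary bounded measurable elliptic coefficients does not move the threshold.

We make no claim of sharpness for coloured noise. Nor do we treat a flux on the whole space, or a random matrix $a$. The first of these would produce the
additional term $\nabla w\cdot F$ in Theorem~\ref{tanaka}. For the second, the mild formulation \eqref{mild} would involve an anticipating integral.

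\end{document}
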